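\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theoint}{Theorem}
\renewcommand{\thetheoint}{\Alph{theoint}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}

\begin{document}
\title[Quadric surfaces in small cubes]{Quadric surfaces modulo a prime in small cubes}
\author{Claude}
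\date{Autonomous unpublished manuscript}
\subjclass{11D79, 11L05, 11L40, 11T23.}
\keywords{Quadratic congruences, Sali\'e sums, short exponential sums.}

\begin{abstract}
By the completion method, the zeros modulo a prime $p$ of a quadratic polynomial in three variables, other than a cylinder, are equidistributed in all cubes of side $p^{2/3+\varepsilon}$. D.~R.~Heath-Brown (2016) went below the exponent $2/3$ for the smallest zero of a non-singular form. We go below it for the equidistribution problem. The expected asymptotic formula holds, with a power saving, for every such polynomial and every cube of side at least $p^{2/3-\delta}$, where $\delta<1/2748$ is fixed. The main step is a bound for sums of Sali\'e sums over the values of an arbitrary non-singular ternary quadratic form, which is non-trivial on cubes of side $p^{3/10+\varepsilon}$.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

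\subsection{Background}
Let $p$ be an odd prime and let $F$ be a polynomial of degree $2$ in three variables over $\F_p$. A \emph{cube of side $B$} is a set $\cB=z+\{1,\dots,B\}^3$ with $z\in\Z^3$. We are interested in
\[
N(F;\cB)\coloneqq\abs{\{x\in\cB : F(x)\equiv 0 \bmod p\}}.
\]
We say that $F$ is \emph{non-cylindrical} if there is no $w\neq 0$ in $\F_p^3$ such that $F(x+w)=F(x)$ identically. This means that no linear change of coordinates reduces $F$ to a polynomial in two variables. The surface $F=0$ is then a central quadric, a cone or a paraboloid, and it has $p^2+O(p)$ points over $\F_p$.

The standard way to estimate $N(F;\cB)$ is to complete the sum, as in the P\'olya--Vinogradov inequality. See J.~H.~H.~Chalk and K.~S.~Williams~\cite{ChWi} for early work, and \'E.~Fouvry~\cite{Fo} for general varieties. For non-cylindrical $F$ and $B\leq p$ this gives
\begin{equation}\label{eq_classical}
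N(F;\cB)=\frac{B^3}{p}+O\left(p\log^3p\right),
\end{equation}
which is an asymptotic formula when $B\geq p^{2/3+\varepsilon}$. The complete sums behind~\eqref{eq_classical} are known exactly and have size about $p$. To go further one needs cancellation between them, in a sum over a dual cube of side about $p^{1/3}$.

Smaller exponents are known for some related questions. D.~R.~Heath-Brown~\cite{HB} proved that a non-singular ternary form has a non-trivial zero of size $O(p^{5/8+\varepsilon})$. His argument uses planes through the origin. It does not count the zeros, and it does not apply to other cubes or to inhomogeneous congruences. He also points out that the corresponding dual sum, a character sum over the values of a ternary form, resists his methods on cubes of side at most $p^{1/3}$. For homogeneous congruences, there are asymptotic formulas below the exponent $2/3$ modulo high powers of a fixed prime, by S.~Baier and A.~Haldar~\cite{BaHa} and A.~Haldar~\cite{Ha}, and for almost all diagonal forms, by S.~Baier and A.~Chattopadhyay~\cite{BaCh}. Some congruences with a multiplicative structure can be treated by character sums, as in the work of I.~Shparlinski~\cite{Sh}. For an arbitrary quadric and an arbitrary cube modulo a prime, we know of no earlier improvement of the exponent $2/3$.

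\subsection{Our results and approach}
We show that $2/3$ is not the limit for any non-cylindrical quadric.

\begin{theoint}[Equidistribution in small cubes]\label{theo_A}
Let $0\leq\delta<1/2748$ and put $\eta=(1/2748-\delta)/3$. For every odd prime $p$, every non-cylindrical polynomial $F$ of degree $2$ in three variables over $\F_p$ and every cube $\cB$ of side $B$ with $p^{2/3-\delta}\leq B\leq p$,
\[
N(F;\cB)=\frac{B^3}{p}\left(1+O_\delta\left(p^{-\eta}\right)\right).
\]
\end{theoint}

For instance, if $p$ is large and $p\nmid a_1a_2a_3$, then for every $c$ the congruence
\[
a_1x_1^2+a_2x_2^2+a_3x_3^2\equiv c \bmod p
\]
has a solution with $x_1$, $x_2$, $x_3$ in any three prescribed intervals of length $p^{2/3-1/2749}$.

The polynomial $x_1^2+x_2^2+x_3^2+1$ shows that the exponent cannot be less than $1/2$, and Theorem~\ref{theo_A} is far from this value. It also says nothing about cylinders. These include $x_1x_2-c$, for which the question is the distribution of a modular hyperbola in small squares.

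The dual sums involve the function
\[
K(m)\coloneqq\sum_{\substack{y\in\F_p\\ y^2=m}}e_p(y),
\]
which is a normalized Sali\'e sum. It is real-valued and bounded by $2$. We consider three types of functions $\Phi$ on $\F_p^3$.
\begin{itemize}
\item \emph{Central type}: $\Phi(h)=K(Q(h))$, where $Q$ is a non-singular quadratic form.
\item \emph{Conical type}: $\Phi(h)=\chi(Q(h))$, where $Q$ is a non-singular quadratic form and $\chi$ is the Legendre symbol.
\item \emph{Parabolic type}: $\Phi(h)=e_p(G(h)/L(h))$ if $L(h)\neq 0$ and $\Phi(h)=0$ otherwise. Here $L$ is a non-zero linear form and $G$ is a quadratic form whose restriction to $\ker L$ is non-singular.
\end{itemize}
For $R\geq 1$ and $\xi\in\R^3$, let
\[
S_\Phi(R;\xi)\coloneqq\sum_{h\in\Z^3\cap[-R,R]^3}\Phi(h)e(\xi\cdot h).
\]

\begin{theoint}[Short dual sums]\label{theo_B}
Let $p$ be an odd prime, $1\leq R\leq p^{2/5}$, $\xi\in\R^3$ and $\varepsilon>0$.
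\begin{enumerate}
\item If $\Phi$ is of central type then, for every integer $r\geq 3$,
\[
S_\Phi(R;\xi)\ll_{r,\varepsilon}R^3p^{\varepsilon}\left(\frac{p^{3/2+1/(r-1)}}{R^5}\right)^{1/(6r)}.
\]
\item If $\Phi$ is of conical or parabolic type then, for every integer $k\geq 5$,
\[
S_\Phi(R;\xi)\ll_{k,\varepsilon}R^3p^{\varepsilon}\left(\frac{p^{1+2/(k-1)}}{R^{7/2}}\right)^{1/(2k)}.
\]
\end{enumerate}
\end{theoint}

These bounds save a power of $p$ for $R\geq p^{3/10+\varepsilon}$ and for $R\geq p^{2/7+\varepsilon}$ respectively. Both exponents are less than $1/3$, which is what Theorem~\ref{theo_A} requires.

The proof starts from the method of D.~A.~Burgess~\cite{Bu}, with shifts along vectors as in the work of M.-C.~Chang~\cite{Ch} and Heath-Brown~\cite{HB} on binary forms. We cut the cube into short progressions $a+vb$. On such a progression, $Q$ is the quadratic polynomial in $v$ given by the Gram matrix of $a$ and $b$. So the six coordinates of $(a,b)$ enter through only three parameters. Two things then have to be proved.

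The first is that the Gram matrices are well spread modulo $p$. A ternary form does not factor, so the multiplicative arguments used for binary forms are not available. We use the geometry of numbers instead, and we keep only one direction $b$ for each value of $Q(b)$. This produces almost $R^5$ matrices, whatever the coefficients of $Q$ are.

The second is square-root cancellation, for most shifts, in a complete sum of products of Sali\'e sums over the three parameters. We follow an idea of J.~Xu~\cite{Xu}, developed by \'E.~Fouvry, E.~Kowalski, Ph.~Michel and W.~Sawin~\cite{FKMS}, which bounds the dimension of the set of bad shifts by means of a moment. Here homogeneity turns the complete sum into a difference of two point counts. This lets us use the theorem of Z.~Chatzidakis, L.~van den Dries and A.~Macintyre~\cite{CDM} on definable sets in place of sheaf theory.

In the conical and parabolic cases there are only two parameters. The complete sums are then classical, and the multiples of a single direction are enough.

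\subsection{Organization of the paper}
Section~\ref{sec_back} gives the Fourier transform of a quadric and the form of Burgess's inequality that we use. The counting estimates are in Section~\ref{sec_count} and the complete sums are in Section~\ref{sec_complete}. Section~\ref{sec_proofs} puts these together.

\subsection{Notation}
We write $e(t)\coloneqq\exp(2i\pi t)$ and $e_p(t)\coloneqq e(t/p)$. For $x\in\R^3$, $\abs{x}$ is the supremum norm, and
\[
\cC(X)\coloneqq\{x\in\Z^3 : \abs{x}\leq X\}.
\]
The cardinality of a finite set $\cA$ is $\abs{\cA}$. Forms and polynomials have coefficients in $\F_p$ and are evaluated at integer vectors by reduction. If $Q(x)=x^{\mathsf T}Ax$ with $A$ symmetric, we put $\langle x,y\rangle\coloneqq x^{\mathsf T}Ay$. If $A$ is invertible, we put $Q^*(x)\coloneqq x^{\mathsf T}A^{-1}x$.

Implied constants may depend on $\varepsilon$, $\delta$, $k$ and $r$. They never depend on $p$, on the forms, on the cube or on $\xi$. Both theorems are trivial for bounded $p$, so we always assume that $p$ is large in terms of these parameters.

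\section{Background on completion and on Burgess's method}\label{sec_back}

\subsection{The Fourier transform of a quadric}
For $h\in\F_p^3$, let
\[
\widehat{F}(h)\coloneqq\sum_{\substack{x\in\F_p^3\\ F(x)=0}}e_p(h\cdot x).
\]
The following evaluation is classical.

\begin{lemma}\label{lemma_fourier}
Let $F$ be non-cylindrical of degree $2$. After a translation of the variable, there are a sign $\epsilon$ and a function $\Phi$ of central, conical or parabolic type such that, for all $h\in\F_p^3$,
\[
\widehat{F}(h)=p^2\mathbf{1}_{h=0}+\epsilon p\,\Phi(h).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma_fourier}]
Write $F(x)=Q(x)+l\cdot x+c_0$ with $Q(x)=x^{\mathsf T}Ax$. The hypothesis says that no $w\neq 0$ satisfies both $Aw=0$ and $l\cdot w=0$. In particular $A$ has rank $2$ or $3$. Let $\tau$ be the quadratic Gauss sum, so that $\tau^2=\chi(-1)p$.

If $A$ has rank $3$, we translate so that $F=Q-c$. Detecting the equation by additive characters and completing the square, we get
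\[
\widehat{F}(h)=p^2\mathbf{1}_{h=0}+\frac{\tau^3\chi(\det A)}{p}\sum_{t\in\F_p^\times}\chi(t)e_p\left(-ct-\frac{Q^*(h)}{4t}\right).
\]
If $c=0$, the sum over $t$ is $\tau\chi(-Q^*(h))$. If $c\neq 0$, it is $\tau\chi(-c)K(cQ^*(h))$. This is Sali\'e's formula~\cite[Lemma~12.4]{IwKo} when $Q^*(h)\neq 0$, and it is a Gauss sum when $Q^*(h)=0$.

If $A$ has rank $2$, choose $w\in\ker A$ with $l\cdot w=1$, and a basis $u_1,u_2$ of the plane $l\cdot x=0$. After a translation along $w$,
\[
F(y_1u_1+y_2u_2+y_3w)=q(y_1,y_2)+y_3,
\]
where $q$ is a non-singular binary form. Put $L(h)=h\cdot w$. Then
\[
\widehat{F}(h)=\sum_{y_1,y_2\in\F_p}e_p\bigl(-L(h)q(y_1,y_2)+(h\cdot u_1)y_1+(h\cdot u_2)y_2\bigr).
\]
This is $p^2\mathbf{1}_{h=0}$ if $L(h)=0$. Otherwise it is $\tau^2\chi(\det q)e_p(G(h)/L(h))$ with $G(h)=q^*(h\cdot u_1,h\cdot u_2)/4$. Since $h\cdot u_1$ and $h\cdot u_2$ are coordinates on $\ker L$, the form $G$ is non-singular there.
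\end{proof}

\subsection{Averaging over short progressions}
Let $k$ and $V$ be positive integers. For a finite family $\Psi=(\Psi_t)_{t\in\cT}$ of complex-valued functions on $\{1,\dots,V\}$, define
\[
\cM_k(\Psi;V)\coloneqq\sum_{\substack{1\leq v_1,\dots,v_{2k}\leq V\\ v_1+\dots+v_k=v_{k+1}+\dots+v_{2k}}}\abs{\sum_{t\in\cT}\prod_{i=1}^k\Psi_t(v_i)\overline{\Psi_t(v_{k+i})}}.
\]

\begin{lemma}\label{lemma_burgess}
Let $\Phi$ be a function on $\Z^3$ bounded by $2$, let $R\geq V$ and let $\cD$ be a non-empty subset of $\cC(R/V)$. Let $\Omega\subset\cC(2R)\times\cD$ contain all but $O(R^2\abs{\cD})$ pairs. Assume that there is a map $t\colon\Omega\to\cT$ with
\[
\Phi(a+vb)=\Psi_{t(a,b)}(v)\qquad\bigl((a,b)\in\Omega,\ 1\leq v\leq V\bigr).
\]
Let $E$ be the number of ordered pairs of elements of $\Omega$ with the same image under this map. Then, for every $\xi\in\R^3$,
\[
S_\Phi(R;\xi)\ll R^2+R^3\log(2V)\left(\frac{E}{R^6\abs{\cD}^2}\cdot\frac{\cM_k(\Psi;V)}{V^{2k-1}}\right)^{1/(2k)}.
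\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma_burgess}]
Put $P_t(\theta)=\sum_{v=1}^V\Psi_t(v)e(v\theta)$ and $M_t=\max_\theta\abs{P_t(\theta)}$. The trigonometric polynomial $P_t^k$ has at most $kV$ terms. By the Cauchy--Schwarz inequality and Parseval's identity,
\begin{equation}\label{eq_sup}
\sum_{t\in\cT}M_t^{2k}\leq kV\sum_{t\in\cT}\int_0^1\abs{P_t(\theta)}^{2k}\mathrm{d}\theta\leq kV\cM_k(\Psi;V).
\end{equation}
The change of variable $h=a+vb$, averaged over $b$ and $v$, gives
\[
S_\Phi(R;\xi)=\frac{1}{\abs{\cD}V}\sum_{b\in\cD}\sum_{a\in\cC(2R)}e(\xi\cdot a)\sum_{\substack{1\leq v\leq V\\ a+vb\in\cC(R)}}\Phi(a+vb)e(v\,\xi\cdot b).
\]
The pairs outside $\Omega$ contribute $O(R^2)$. For a pair in $\Omega$, the variable $v$ runs over an interval. The inner sum is therefore a value of the convolution of $P_{t(a,b)}$ with a Dirichlet kernel, and it is $O(M_{t(a,b)}\log(2V))$.

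Let $\rho(t)$ be the number of preimages of $t$ in $\Omega$. H\"older's inequality gives
\[
\sum_{t}\rho(t)M_t\leq\Bigl(\sum_t\rho(t)\Bigr)^{1-1/k}\Bigl(\sum_t\rho(t)^2\Bigr)^{1/(2k)}\Bigl(\sum_tM_t^{2k}\Bigr)^{1/(2k)}.
\]
On the right, the first sum is $O(R^3\abs{\cD})$, the second is $E$ and the third is bounded by~\eqref{eq_sup}.
\end{proof}

\section{On quadratic congruences in very small cubes}\label{sec_count}

The quantities $\abs{\cD}$ and $E$ in Lemma~\ref{lemma_burgess} will be controlled by the next proposition. What matters is its uniformity in the coefficients.

\begin{proposition}[Counting estimates]\label{propo_count}
Let $1\leq X\leq 2p^{2/5}$. Let $Q$ be a non-singular ternary quadratic form, $L$ a non-zero linear form and $g$ a polynomial of degree exactly $2$ in two variables.
\begin{enumerate}
\item The form $Q$ takes $\gg X^2$ distinct values on $\cC(X)$.
\item There are $O(X^3\log(2X))$ pairs $(a,a')\in\cC(X)^2$ with $L(a)=L(a')$ and $Q(a)=Q(a')$.
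\item There are $O(X^{3/2})$ vectors $a\in\cC(X)$ with $Q(a)=0$.
\item There are $O(X^{3/2+\varepsilon})$ vectors $a\in\cC(X)$ with $a_1=g(a_2,a_3)$ in $\F_p$.
\end{enumerate}
\end{proposition}

Part~(3), with the argument given below, is indicated in the introduction of~\cite{HB}. Parts~(1) and~(2) need two lemmas.

Put $Y=2X$, so that $2Y^2<p$. The cross product of two vectors of $\cC(Y)$ has entries of size at most $2Y^2$. Hence
\begin{equation}\label{eq_prop}
\text{vectors of $\cC(Y)$ that are proportional modulo $p$ are proportional over $\Q$.}
\end{equation}
Let $A$ be the matrix of $Q$. For $w\neq 0$ in $\cC(Y)$, let
\[
m(w)\coloneqq\abs{\{s\in\cC(Y) : \langle w,s\rangle=0\}}.
\]
Let $\nu(w)$ be a shortest integer vector whose reduction is a non-zero multiple of $Aw$. We choose it to depend only on the line spanned by $w$ in $\F_p^3$.

\begin{lemma}\label{lemma_m}
For every $w\neq 0$ in $\cC(Y)$,
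\[
m(w)\ll Y+\frac{Y^2}{\abs{\nu(w)}}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma_m}]
We use a standard fact from the geometry of numbers. If a symmetric convex body in $\R^d$ contains $d$ linearly independent points of a lattice, then the number of lattice points in it is $O_d(1)$ times its volume divided by the covolume of the lattice.

The vectors $s$ counted by $m(w)$ lie in a lattice of covolume $p$. If they span $\R^3$, then $m(w)\ll Y^3/p\leq Y$. If they lie on a line, then $m(w)\ll Y$.

Otherwise they span a plane, with a primitive normal vector $n\in\Z^3$. Two of them are independent over $\Q$, hence modulo $p$ by~\eqref{eq_prop}. Modulo $p$, both $n$ and $Aw$ are non-zero and have zero dot product with these two vectors. So $n$ and $Aw$ are proportional modulo $p$, and $\abs{n}\geq\abs{\nu(w)}$. The integer points of the plane form a lattice of covolume at least $\abs{n}$. Thus $m(w)\ll Y^2/\abs{\nu(w)}$.
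\end{proof}

\begin{lemma}\label{lemma_summ}
We have
\[
\sum_{\substack{w\in\cC(Y)\\ w\neq 0}}m(w)\ll Y^4\qquad\text{and}\qquad\sum_{\substack{w\in\cC(Y),\ w\neq 0\\ L(w)=0}}m(w)\ll Y^3\log(2Y).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma_summ}]
Let $W$ be $\F_p^3$ or $\ker L$, and let $d$ be its dimension. For $1\leq Z\leq Y$, a subspace $W'$ of $\F_p^3$ of dimension $d$ contains the reductions of $O(Z^d)$ vectors of $\cC(Z)$. By dyadic summation,
\[
\sigma(W')\coloneqq\sum_{\substack{x\in\cC(Y),\ x\neq 0\\ x\bmod p\,\in W'}}\frac{1}{\abs{x}^2}\ll
\begin{cases}
Y&\text{if }d=3,\\
\log(2Y)&\text{if }d=2.
\end{cases}
\]
We sum the bound of Lemma~\ref{lemma_m} over the $w$ with reduction in $W$. The term $Y$ contributes $O(Y^{d+1})$, and it absorbs the second term when $\abs{\nu(w)}>Y$.

Each remaining $w$ is one of at most $Y/\abs{w_0}$ positive multiples of a primitive vector $w_0$, and $\nu(w)=\nu(w_0)$. The reduction of $w_0$ lies in $W$ and that of $\nu(w_0)$ lies in $AW$. Since $A$ is invertible, \eqref{eq_prop} shows that the map $w_0\mapsto\nu(w_0)$ is at most two-to-one. So these $w$ contribute
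\[
\ll Y^3\sum_{w_0}\frac{1}{\abs{w_0}\abs{\nu(w_0)}}\leq Y^3\sum_{w_0}\left(\frac{1}{\abs{w_0}^2}+\frac{1}{\abs{\nu(w_0)}^2}\right)\ll Y^3\bigl(\sigma(W)+\sigma(AW)\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propo_count}]
For $a,a'\in\cC(X)$, the vectors $w=a-a'$ and $s=a+a'$ lie in $\cC(Y)$, and $Q(a)-Q(a')=\langle w,s\rangle$. There are $O(X^3)$ pairs with $w=0$. The second bound of Lemma~\ref{lemma_summ} therefore gives~(2). The first bound shows that $Q(a)=Q(a')$ for $O(X^4)$ pairs. By the Cauchy--Schwarz inequality, $Q$ takes $\gg X^6/X^4$ values, which is~(1).

We turn to~(3). By the pigeonhole principle, each $a\in\cC(X)$ satisfies $n\cdot a=0$ for some primitive $n\in\Z^3$ with $\abs{n}\ll X^{1/2}$. There are $O(X^{3/2})$ such vectors $n$. Each of them defines a line in the projective plane over $\F_p$, which meets the smooth conic $Q=0$ in at most two points. By~\eqref{eq_prop}, each point comes from at most two primitive vectors of $\cC(X)$. So there are $O(X^{3/2})$ primitive zeros, and the total number of zeros is $\ll 1+\sum_{d\leq X}(X/d)^{3/2}\ll X^{3/2}$.

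For~(4), choose a vector among $(1,0)$, $(0,1)$ and $(1,1)$ at which the quadratic part of $g$ does not vanish. The range of $(a_2,a_3)$ is covered by $O(X)$ progressions with this difference, each indexed by the integers $s\in[0,2X]$. On each of them $g$ becomes a quadratic polynomial $g_0(s)$ with leading coefficient $\gamma\neq 0$. Let $\cA$ be the set of $s$ for which $g_0(s)$ has a representative in $[-X,X]$. It is enough to show that $\abs{\cA}\ll X^{1/2+\varepsilon}$.

For each $u\in\cA-\cA$, fix $s_u$ such that $s_u$ and $s_u+u$ lie in $\cA$. Any pair of elements of $\cA$ with difference $u$ has the form $(s_u+u',s_u+u+u')$, and
\[
2\gamma uu'=g_0(s_u+u+u')-g_0(s_u+u')-g_0(s_u+u)+g_0(s_u).
\]
So $\abs{\cA}^2$ is at most the number of integer pairs $(u,u')$ with $\abs{u},\abs{u'}\leq 2X$ for which $2\gamma uu'$ has a representative in $[-4X,4X]$. Since $\abs{uu'}<p/2$, the integer $uu'$ takes $O(X)$ values. The value $0$ comes from $O(X)$ pairs, and each other value from $O(X^{\varepsilon})$ pairs by the divisor bound. Hence $\abs{\cA}^2\ll X^{1+\varepsilon}$.
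\end{proof}

\section{On complete sums of products via definable sets}\label{sec_complete}

Let $\cF$ be the set of square-free polynomials of degree exactly $2$ in one variable over $\F_p$. We need three families of functions:
\begin{align*}
\Psi^{\mathrm{cen}}_f(v)&\coloneqq K(f(v)) &&(f\in\cF),\\
\Psi^{\mathrm{con}}_{\alpha,\beta}(v)&\coloneqq\chi\left((v+\beta)^2-\alpha\right) &&(\alpha,\beta\in\F_p),\\
\Psi^{\mathrm{par}}_{\alpha,\beta}(v)&\coloneqq e_p\bigl(\alpha/(v+\beta)\bigr) &&(\alpha,\beta\in\F_p).
\end{align*}
The last function is $0$ when $v+\beta=0$.

\begin{proposition}[Moment estimates]\label{propo_moment}
Let $r$, $k$ and $V$ be positive integers with $V\leq p$. Then
\begin{equation}\label{eq_mom1}
\cM_{3r}\left(\Psi^{\mathrm{cen}};V\right)\ll p^{3/2}V^{6r-1}+p^2V^{5r}+p^3V^{3r}
\end{equation}
and
\begin{equation}\label{eq_mom2}
\cM_k\left(\Psi^{\mathrm{con}};V\right)+\cM_k\left(\Psi^{\mathrm{par}};V\right)\ll pV^{2k-1}+p^2V^k.
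\end{equation}
\end{proposition}

The work is in~\eqref{eq_mom1}. For $\bv\in\F_p^{6r}$, put
\[
\Sigma(\bv)\coloneqq\sum_{f\in\cF}\prod_{i=1}^{6r}K(f(v_i)).
\]
We first bound a moment of this real number over the whole of $\F_p^{6r}$. We then pass to shifts in $\{1,\dots,V\}^{6r}$.

\begin{lemma}\label{lemma_dual}
We have
\[
\sum_{\bv\in\F_p^{6r}}\Sigma(\bv)^{2r}\ll p^{9r}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma_dual}]
Exchanging the summations gives
\begin{equation}\label{eq_swap}
\sum_{\bv\in\F_p^{6r}}\Sigma(\bv)^{2r}=\sum_{f_1,\dots,f_{2r}\in\cF}\Biggl(\sum_{v\in\F_p}\prod_{j=1}^{2r}K(f_j(v))\Biggr)^{6r}.
\end{equation}
The inner sum is the sum of $e_p(y_1+\dots+y_{2r})$ over the $\F_p$-points of the affine curve
\[
\Gamma\colon\quad y_j^2=f_j(v)\qquad(1\leq j\leq 2r),
\]
which has degree at most $4^r$. We use Weil's bound in the form given by E.~Bombieri~\cite[Theorem~6]{Bo}. It says that, for large $p$, an additive character sum with a linear phase over a curve of bounded degree is $O(p^{1/2})$, provided that the phase is non-constant on each geometrically irreducible component.

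Let $g_1,\dots,g_n$ be the distinct monic polynomials proportional to the $f_j$. Let $J_i$ be the set of $j$ such that $f_j$ is proportional to $g_i$, and write $f_j=\lambda_jg_i$ for $j\in J_i$. The curve $\Gamma$ is finite and flat over the $v$-line, so each component dominates that line. In the function field of a component over $\overline{\F}_p$,
\[
y_1+\dots+y_{2r}=\sum_{i=1}^n\Bigl(\sum_{j\in J_i}\pm\sqrt{\lambda_j}\Bigr)\sqrt{g_i(v)}
\]
for some choice of signs. The polynomials $1,g_1,\dots,g_n$ are monic, square-free and distinct. So they lie in distinct square classes of $\overline{\F}_p(v)$, and their square roots are linearly independent over this field. Hence the inner sum in~\eqref{eq_swap} is $O(p^{1/2})$ unless, for some signs,
\begin{equation}\label{eq_exc}
\sum_{j\in J_i}\pm\sqrt{\lambda_j}=0\qquad(1\leq i\leq n).
\end{equation}

Fix the partition $(J_i)$ and assume~\eqref{eq_exc}. Then $\abs{J_i}\geq 2$ for each $i$, since no $\lambda_j$ is zero. There are at most $p^2$ choices for $g_i$ and $O(p^{\abs{J_i}-1})$ choices for $(\lambda_j)_{j\in J_i}$. As $\abs{J_i}+1\leq 3\abs{J_i}/2$, only $O(p^{3r})$ tuples $(f_j)$ satisfy~\eqref{eq_exc}. For these we bound the inner sum by $O(p)$. Altogether, \eqref{eq_swap} is $\ll p^{6r}\cdot p^{3r}+p^{3r}\cdot p^{6r}$.
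\end{proof}

A \emph{definable family} is a collection of sets
\[
D_{p,z}=\{x\in\F_p^n : \phi(x;z)\text{ holds in }\F_p\}\qquad(z\in\F_p^{n'}),
\]
where $\phi$ is a first-order formula in the language of rings that does not depend on $p$. We allow $n'=0$. We quote the Main Theorem of~\cite{CDM}, with the empty set assigned the pair $(0,0)$.

\begin{lemma}[Chatzidakis--van den Dries--Macintyre~\cite{CDM}]\label{lemma_cdm}
For each definable family there are a constant $C$ and a finite set of pairs $(d,\mu)\in(\Z_{\geq 0}\times\Q_{>0})\cup\{(0,0)\}$ such that every $D_{p,z}$ satisfies
\[
\bigl\lvert\,\abs{D_{p,z}}-\mu p^d\,\bigr\rvert\leq Cp^{d-1/2}
\]
for one of these pairs. For each pair, the set of $z$ for which this inequality holds is defined by a formula that does not depend on $p$.
\end{lemma}

\begin{lemma}\label{lemma_box}
Consider a definable family of subsets of $\F_p^n$, a constant $C_0$ and an integer $d\geq 0$. If $\abs{D_{p,z}}\leq C_0p^d$ then, for every non-empty $\cA\subset\F_p$,
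\[
\abs{D_{p,z}\cap\cA^n}\ll\abs{\cA}^d.
\]
The implied constant depends only on the formula, on $C_0$ and on $d$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma_box}]
We use induction on $n$. The statement is clear if $d=0$ or $d\geq n$. Otherwise, consider the fibres of $D_{p,z}$ above the first coordinate. They form a definable family of subsets of $\F_p^{n-1}$. By Lemma~\ref{lemma_cdm}, there is a constant $C_1$ such that each fibre has either at most $C_1p^{d-1}$ or at least $p^d/C_1$ elements.

By induction, a fibre of the first kind has $O(\abs{\cA}^{d-1})$ points in $\cA^{n-1}$, and at most $\abs{\cA}$ such fibres are relevant. There are at most $C_0C_1$ fibres of the second kind. Each has at most $C_0p^d$ elements, and so has $O(\abs{\cA}^d)$ points in $\cA^{n-1}$, again by induction.
\end{proof}

\begin{lemma}\label{lemma_strata}
There are subsets $Z_2$ and $Z_3$ of $\F_p^{6r}$, defined by formulas that depend only on $r$, such that
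\[
\abs{\Sigma(\bv)}\asymp p^3\ \text{ on }Z_3,\qquad\abs{\Sigma(\bv)}\asymp p^2\ \text{ on }Z_2,\qquad\Sigma(\bv)\ll p^{3/2}\ \text{ elsewhere}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma_strata}]
For $s\in\F_p$, let $N_s(\bv)$ be the number of $(f,y)\in\cF\times\F_p^{6r}$ such that
\[
y_i^2=f(v_i)\quad(1\leq i\leq 6r)\qquad\text{and}\qquad y_1+\dots+y_{6r}=s.
\]
For $s\neq 0$, the map $(f,y)\mapsto(s^2f,sy)$ shows that $N_s(\bv)=N_1(\bv)$. Therefore
\[
\Sigma(\bv)=\sum_{s\in\F_p}N_s(\bv)e_p(s)=N_0(\bv)-N_1(\bv).
\]
Moreover $N_0(\bv)+(p-1)N_1(\bv)\leq 2^{6r}p^3$, so $N_0(\bv)\ll p^3$ and $N_1(\bv)\ll p^2$.

Both $N_0$ and $N_1$ count the points of a definable family with parameter $\bv$, so Lemma~\ref{lemma_cdm} applies. As $p$ is large, a pair $(d,\mu)$ with $d\geq 1$ excludes all other pairs, and we have $d\leq 3$ for $N_0$ and $d\leq 2$ for $N_1$. Let $Z_3$ be the set where $N_0$ has $d=3$. There $\abs{\Sigma(\bv)}\asymp p^3$. Outside $Z_3$,
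\[
N_s(\bv)=\mu_s(\bv)p^2+O\left(p^{3/2}\right)\qquad(s=0,1),
\]
where $\mu_s(\bv)=\mu$ if $d=2$ and $\mu_s(\bv)=0$ if $d<2$. The functions $\mu_0$ and $\mu_1$ take values in a finite set independent of $p$, and their level sets are definable. We take for $Z_2$ the set of $\bv\notin Z_3$ with $\mu_0(\bv)\neq\mu_1(\bv)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propo_moment}]
Lemmas~\ref{lemma_dual} and~\ref{lemma_strata} give $\abs{Z_2}\ll p^{5r}$ and $\abs{Z_3}\ll p^{3r}$. By Lemma~\ref{lemma_box}, these sets have $O(V^{5r})$ and $O(V^{3r})$ points in $\{1,\dots,V\}^{6r}$. They contribute $O(p^2V^{5r}+p^3V^{3r})$ to $\cM_{3r}(\Psi^{\mathrm{cen}};V)$. Because of the linear condition in the definition of $\cM_{3r}$, there are at most $V^{6r-1}$ other terms, and each is $O(p^{3/2})$. This proves~\eqref{eq_mom1}.

The complete sums in~\eqref{eq_mom2} are of a familiar kind; compare~\cite{HB} for the first and~\cite{FrIw} for the second. In the conical case, $(v+\beta)^2-\alpha$ runs over all monic quadratic polynomials in $v$. Put $P(u)=\prod_{i=1}^{2k}(v_i-u)$ and sort these polynomials by their roots. The complete sum becomes
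\[
\frac12\Bigl(\sum_{u\in\F_p}\chi(P(u))\Bigr)^2+\frac12\sum_{u\in\F_{p^2}}\chi\left(\mathrm{N}_{\F_{p^2}/\F_p}(P(u))\right).
\]
By Weil's bound over $\F_p$ and $\F_{p^2}$, this is $O(p)$ unless $P$ is a square.

In the parabolic case, summing over $\alpha$ shows that the complete sum is $p$ times the number of $\beta\notin\{-v_1,\dots,-v_{2k}\}$ with
\[
\sum_{i=1}^k\left(\frac{1}{v_i+\beta}-\frac{1}{v_{k+i}+\beta}\right)=0.
\]
So it is $O(p)$ unless $(v_{k+1},\dots,v_{2k})$ is a permutation of $(v_1,\dots,v_k)$.

In both cases there are $O(V^k)$ exceptional tuples, and for them the complete sum is at most $p^2$ in absolute value. This proves~\eqref{eq_mom2}.
\end{proof}

\section{Proof of Theorems~\ref{theo_A} and~\ref{theo_B}}\label{sec_proofs}

\begin{proof}[Proof of Theorem~\ref{theo_B}, part (1)]
Let $\Phi=K\circ Q$. The bound is trivial unless $R\geq p^{3/10}$, which we assume. Put
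\[
V=\left\lceil p^{1/(2r-2)}\right\rceil\qquad\text{and}\qquad U=R/V.
\]
Since $r\geq 3$, we have $U\gg p^{1/20}$. By Proposition~\ref{propo_count}~(1), there is a set $\cD\subset\cC(U)$ with $\abs{\cD}\gg U^2$ on which the values of $Q$ are non-zero and pairwise distinct.

To $(a,b)\in\cC(2R)\times\cD$ we attach the polynomial
\[
f_{a,b}(v)=Q(a+vb)=Q(b)v^2+2\langle a,b\rangle v+Q(a).
\]
It lies in $\cF$ unless $\langle a,b\rangle^2-Q(a)Q(b)=0$. For fixed $b$, this expression is a non-zero quadratic form in $a$, since $Q$ has rank $3$ and $Q(b)\neq 0$. So it vanishes for $O(R^2)$ vectors $a$. Let $\Omega$ consist of the remaining pairs. Then Lemma~\ref{lemma_burgess} applies with $k=3r$, $\Psi=\Psi^{\mathrm{cen}}$ and $t(a,b)=f_{a,b}$.

If $f_{a,b}=f_{a',b'}$, then $b=b'$ by the choice of $\cD$. Hence $\langle a,b\rangle=\langle a',b\rangle$ and $Q(a)=Q(a')$. Proposition~\ref{propo_count}~(2) gives $E\ll\abs{\cD}R^3\log p$, so that
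\[
\frac{E}{R^6\abs{\cD}^2}\ll\frac{V^2\log p}{R^5}\ll\frac{p^{1/(r-1)}\log p}{R^5}.
\]
Since $V^{r-1}\geq p^{1/2}$, the bound~\eqref{eq_mom1} gives $\cM_{3r}(\Psi^{\mathrm{cen}};V)\ll p^{3/2}V^{6r-1}$. Lemma~\ref{lemma_burgess} now yields the stated estimate, which dominates the term $R^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo_B}, part (2)]
We may assume that $R\geq p^{2/7}$. We first put both types in a common shape.

In the conical case, choose $b_0\in\{0,1\}^3$ with $Q(b_0)\neq 0$. Put
\[
L(h)=\frac{\langle h,b_0\rangle}{Q(b_0)},\qquad H(h)=L(h)^2-\frac{Q(h)}{Q(b_0)},\qquad j=2.
\]
Up to a constant sign, $\Phi=\chi(L^2-H)$.

In the parabolic case, permute the coordinates so that $L(b_0)\neq 0$ for $b_0=(1,0,0)$, and divide both $G$ and $L$ by $L(b_0)$. Put
\[
H(h)=G(h-L(h)b_0),\qquad j=1.
\]
Then $(G-H)/L$ is a linear form. After changing $\xi$, we may assume that $\Phi=e_p(H/L)$ where $L\neq 0$.

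In both cases $L(b_0)=1$, and $H$ is a quadratic form of rank $2$ that is invariant under translation by $b_0$. In particular $H-\mu L^2$ is non-singular for every $\mu\neq 0$. Let $\Psi$ be $\Psi^{\mathrm{con}}$ or $\Psi^{\mathrm{par}}$, according to the case. For $\ell$ prime to $p$ and all $v$,
\begin{equation}\label{eq_param}
\Phi(a+v\ell b_0)=\Psi_{\alpha,\beta}(v)\qquad\text{with}\qquad(\alpha,\beta)=\left(\frac{H(a)}{\ell^j},\frac{L(a)}{\ell}\right).
\end{equation}

Put $V=\lceil p^{1/(k-1)}\rceil$ and $U=R/V$. Since $k\geq 5$, we have $U\gg p^{1/28}$. Let $\cD$ be the set of the $\ell b_0$ with $\ell\leq U$ prime, so that $\abs{\cD}\gg U/\log p$. Let $\Omega$ be the set of pairs $(a,\ell b_0)\in\cC(2R)\times\cD$ with $L(a)H(a)\neq 0$. This excludes $O(R^2)$ vectors $a$, so Lemma~\ref{lemma_burgess} applies with the map given by~\eqref{eq_param}.

Suppose that $(a,\ell b_0)$ and $(a',\ell'b_0)$ have the same image. If $\ell=\ell'$, then $L$ and $H-L^2$ take the same values at $a$ and $a'$. By Proposition~\ref{propo_count}~(2), this case contributes $O(UR^3\log p)$ to $E$.

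If $\ell\neq\ell'$, then $(a,a')$ determines $\ell/\ell'$ modulo $p$. Since $U^2<p$, it determines the two primes. Moreover
\[
H(a')=\mu L(a')^j,\qquad\text{where }\mu=H(a)/L(a)^j\neq 0.
\]
For $j=2$, this says that $a'$ is a zero of a non-singular form. For $j=1$, it expresses $a_1'$ as a polynomial of degree exactly $2$ in $a_2'$ and $a_3'$. By Proposition~\ref{propo_count}~(3) and~(4), there are $O(R^{3/2+\varepsilon})$ vectors $a'$ for each $a$. Thus $E\ll R^{9/2}p^{\varepsilon}$ and
\[
\frac{E}{R^6\abs{\cD}^2}\ll\frac{V^2p^{2\varepsilon}}{R^{7/2}}\ll\frac{p^{2/(k-1)+2\varepsilon}}{R^{7/2}}.
\]
Since $V^{k-1}\geq p$, the bound~\eqref{eq_mom2} gives $\cM_k(\Psi;V)\ll pV^{2k-1}$. Lemma~\ref{lemma_burgess} concludes the proof, the term $R^2$ being again dominated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo_A}]
A translation of the variable only moves the cube, so we may assume that $\widehat{F}$ is given by Lemma~\ref{lemma_fourier}. Put
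\[
R=p^{1/3+\delta+2\eta}=p^{1/3+1/2748-\eta}.
\]
If $\Phi$ is of central type, Theorem~\ref{theo_B} with $r=13$ gives
\[
S_\Phi(R;\xi)\ll R^{229/78}p^{19/936+\varepsilon}=p^{1-229\eta/78+\varepsilon}.
\]
For the other two types, Theorem~\ref{theo_B} with $k=25$ gives
\[
S_\Phi(R;\xi)\ll R^{293/100}p^{13/600+\varepsilon}\leq p^{1-1/2000+\varepsilon}.
\]
As $0<\eta\leq 1/8244$, in all cases we have
\begin{equation}\label{eq_saving}
\sup_{\xi\in\R^3}\abs{S_\Phi(R;\xi)}\ll p^{1-\eta}.
\end{equation}

Choose smooth functions $\omega^\pm\colon\R^3\to[0,1]$ supported in $[-1,2]^3$ such that
\[
\omega^-\leq\mathbf{1}_{(0,1]^3}\leq\omega^+,\qquad\int_{\R^3}\omega^\pm=1+O\left(p^{-\eta}\right),
\]
and whose partial derivatives of order $n$ are $O_n(p^{n\eta})$. Let $\omega$ be either of them, and let $\widehat{\omega}(\xi)=\int\omega(u)e(-\xi\cdot u)\,\mathrm{d}u$. Write $\cB=z+\{1,\dots,B\}^3$. Poisson summation in each residue class modulo $p$ gives
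\begin{equation}\label{eq_poisson}
\sum_{\substack{x\in\Z^3\\ F(x)\equiv 0\bmod p}}\omega\left(\frac{x-z}{B}\right)=\frac{B^3}{p^3}\sum_{h\in\Z^3}\widehat{\omega}\left(\frac{Bh}{p}\right)e_p(-h\cdot z)\widehat{F}(h).
\end{equation}

Since $B\geq p^{2/3-\delta}$, integration by parts gives $\widehat{\omega}(Bh/p)\ll_n(p^{\eta}\abs{h}/R)^{-n}$ for $h\neq 0$. Also $\widehat{F}(h)\ll p^2$. Taking $n$ large in terms of $\eta$, we see that the terms with $\abs{h}>R$ contribute $O(B^3/p^2)$.

Among the $h$ with $\abs{h}\leq R$, only $h=0$ vanishes modulo $p$. By Lemma~\ref{lemma_fourier} and the definition of $\widehat{\omega}$, these terms contribute
\[
\frac{B^3}{p}\widehat{\omega}(0)+\epsilon\frac{B^3}{p^2}\int_{\R^3}\omega(u)S_\Phi\left(R;-\frac{z+Bu}{p}\right)\mathrm{d}u.
\]
By~\eqref{eq_saving}, this is $(B^3/p)(1+O(p^{-\eta}))$. Finally, $N(F;\cB)$ lies between the values of~\eqref{eq_poisson} for $\omega^-$ and for $\omega^+$.
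\end{proof}

\end{document}
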